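# Ideal magnetohydrodynamics as a limit of the two-fluid Euler–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive three-dimensional compressible ideal magnetohydrodynamics (MHD) from the frictionless two-fluid Euler–Maxwell system. Every smooth periodic barotropic MHD solution without vacuum is a limit of exact two-fluid solutions, in any $C^k$ norm and on any compact subinterval of its lifespan. No smallness, analyticity or dissipation is needed, and the magnetic field may vanish. We also prove that the slow two-fluid motions constructed formally by Burby exist and are stable. The proof turns the skin-depth filter of Besse and Cheverry into an energy correction around a large, variable background.

## 1. The problem and previous results

Let $s\in\{+,-\}$ label ions and electrons, with charges $q_\pm=\pm1$ and masses $m_+=1$, $m_-=\mu$. The pressures $p_s\in C^\infty(0,\infty)$ satisfy $p_s'>0$, and the enthalpies are defined by $h_s'(n)=p_s'(n)/n$. On $\mathbb T^3$, the two-fluid system for $Z=(n_+,n_-,v_+,v_-,E,B)$ is

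$$
\begin{aligned}
&\partial_tn_s+\operatorname{div}(n_sv_s)=0,\\
&m_s(\partial_t+v_s\cdot\nabla)v_s+\nabla h_s(n_s)=\frac{q_s}{\varepsilon}(E+v_s\times B),\\
&\partial_tB+\operatorname{curl}E=0,\qquad \operatorname{curl}B-\kappa\partial_tE=\frac1\varepsilon\sum_sq_sn_sv_s,\\
&\operatorname{div}B=0,\qquad \kappa\operatorname{div}E=\frac1\varepsilon\sum_sq_sn_s .
\end{aligned}\tag{EM}
$$

Here $\varepsilon,\kappa,\mu\in(0,1]$. The parameter $\varepsilon$ is the normalized ion skin depth, and $\sqrt\kappa$ is the ratio of the Alfvén speed to the speed of light. The last line consists of Gauss's laws, which the evolution propagates.

Put $p=p_++p_-$. As $\varepsilon\to0$, one formally obtains the following system for $Y=(n,u,B)$:

$$
\begin{aligned}
&\partial_tn+\operatorname{div}(nu)=0,\\
&(1+\mu)n(\partial_t+u\cdot\nabla)u+\nabla p(n)-\sigma E-J\times B=0,\\
&\partial_tB+\operatorname{curl}E=0,\qquad\operatorname{div}B=0,
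\end{aligned}\tag{M}
$$

where $E=-u\times B$, $\sigma=\kappa\operatorname{div}E$ and $J=\operatorname{curl}B-\kappa\partial_tE$.

For $\kappa=0$, system (M) is **compressible ideal MHD**. For $\kappa>0$ it is ideal MHD with displacement current. The problem is to justify this textbook passage from (EM) to (M).

**Formal results.** Derivations appear in [ADFL, Sh]. Burby [Bu] constructed, for $\kappa=\varepsilon$ and fixed $\mu$, a formal slow manifold to all orders. He proposed that MHD is valid because suitable two-fluid data do not excite the fast waves. His construction does not show that exact solutions follow the expansion.

**Rigorous results.** The closest known limits are the following.

- Li–Peng–Xi [LPX] and Peng–Liu [PL] take non-relativistic quasineutral limits of two-fluid systems. They obtain compressible Euler equations, with no magnetic force.
- Besse and Cheverry [BC1] obtain incompressible extended MHD, at fixed skin depths, for perturbations of vanishing amplitude around an unmagnetized constant state. They study unprepared data in that regime in [BC2].
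- Resistive MHD has been derived from models that already contain friction or a resistive Ohm law [AIM, JL, KKL]. The work [PXZ] on Hall MHD also uses dissipation.
- Electron MHD has been derived from one-species models with fixed ions [BMP, PS, GIRR].

To my knowledge, no rigorous derivation of ideal MHD from (EM) was previously available, even for short times and prepared data.

## 2. Results

Fix $(\kappa_*,\mu_*)\in[0,1]^2$. Let $Y_*=(n_*,u_*,B_*)$ be any $C^\infty$ solution of (M) with these parameters on $[0,T]\times\mathbb T^3$, satisfying

$$n_*>0,\qquad \kappa_*|u_*|^2<1 .$$

The second condition is void in the classical case $\kappa_*=0$. Set

$$Z_*=(n_*,n_*,u_*,u_*,-u_*\times B_*,B_*),\qquad \delta=\varepsilon+|\kappa-\kappa_*|+|\mu-\mu_*|.$$

Constants may depend on these fixed objects and on the pressure laws. They never depend on $\varepsilon,\kappa,\mu$.

**Theorem 1 (derivation of ideal MHD).** For every $A>0$ and integer $k\ge1$ there are $\delta_0,C>0$ with the following property. If $\delta\le\delta_0$ and $\mu\ge\varepsilon^A$, then (EM) has a smooth solution $Z$ on all of $[0,T]$ such that

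$$\|Z-Z_*\|_{C^k([0,T]\times\mathbb T^3)}\le C\delta .$$

No relation between $\varepsilon$ and $\kappa$ is required. The mass ratio may be fixed, or may tend to zero like any power of $\varepsilon$. The estimate includes the electric field, so the ideal Ohm law is part of the conclusion.

For a perturbation $z=(r_+,r_-,w_+,w_-,e,b)$, define

$$\|z\|_{\mathcal E}^2=\sum_s\big(\|r_s\|^2+m_s\|w_s\|^2\big)+\kappa\|e\|^2+\|b\|^2,$$

where $\|\cdot\|$ is the $L^2(\mathbb T^3)$ norm. With $\ell=\varepsilon\mu$ and $D=\ell\nabla_{t,x}$, put

$$\|z\|_{\mathcal E,\nu}=\sum_{|\alpha|\le\nu}\|D^\alpha z\|_{\mathcal E}.$$

Time derivatives at the initial time are computed from the equations.

Section 3 constructs approximate solutions $Z^K$ of every order $K\ge1$. All their space and time derivatives are uniformly bounded. The datum $Z^K(0)$ is computed from $Y_*(0)$ by finitely many differentiations and pointwise operations.

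**Theorem 2 (stability of slow motions).** Consider smooth data for (EM) that have positive densities and satisfy Gauss's laws.

(a) For $\nu\ge4$ and $K\ge1$ there are $\delta_0,c,C>0$ such that, if $\delta\le\delta_0$ and

$$\eta:=\|(Z-Z^K)(0)\|_{\mathcal E,\nu}+\varepsilon^K\le c\,\varepsilon^{5/2}\mu^3,$$

then $Z$ is smooth on $[0,T]$ and $\sup_{[0,T]}\|Z-Z^K\|_{\mathcal E,\nu}\le C\eta$.

(b) For $A>0$ and $k\ge1$ there are $K$ and $\delta_0>0$ such that the following holds when $\delta\le\delta_0$ and $\kappa,\mu\ge\varepsilon^A$. Every datum with $\|Z(0)-Z^K(0)\|_{C^{k+4}}\le\varepsilon^K$ gives a smooth solution on $[0,T]$, and

$$\|Z-Z^K\|_{C^k([0,T]\times\mathbb T^3)}\le\varepsilon^k .$$

Part (b) includes Burby's scaling. It shows that the fast waves stay unexcited to any prescribed order.

The last theorem needs no high-order preparation and no relation among the three parameters.

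**Theorem 3 (convergence in energy).** For every $\Lambda\ge1$ there are $\delta_0,C>0$ such that, if $\delta\le\delta_0$, every $C^1$ solution of (EM) on $[0,T]$ with

$$\Lambda^{-1}\le n_\pm\le\Lambda,\qquad |v_+|+\varepsilon|\nabla v_+|\le\Lambda$$

satisfies

$$\sup_{[0,T]}\|Z-Z_*\|_{\mathcal E}\le C\big(\|(Z-Z_*)(0)\|_{\mathcal E}+\delta\big).$$

The ion velocity gradient may thus be as large as $1/\varepsilon$. No uniform bound is assumed on $v_-$, $E$ or $B$.

**Remarks.**

1. For $\kappa_*=0$, Maxwell's equations and Theorem 1 give $n_+(v_+-v_-)=\varepsilon(\operatorname{curl}B_*+O(\delta))$. Hence the order in $\varepsilon$ is optimal whenever $\operatorname{curl}B_*\not\equiv0$.
2. For $\kappa_*=0$, Theorem 1 also holds at $\kappa=0$, with $Z\in C^k$. To see this, apply it with $k+1$, let $\kappa\to0$ and use Arzelà–Ascoli. System (EM) with $\kappa=0$ is inviscid compressible extended MHD in two-fluid variables. The existence theory for that model in [BC3] requires bulk viscosity.
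3. We do not prove a uniform lifespan for unprepared data, or for $\mu$ smaller than every power of $\varepsilon$. At $\mu=\kappa=0$ the system is Hall MHD, whose incompressible version is ill-posed [JO].

### Method

Besse and Cheverry [BC1] keep the symmetric two-fluid structure, impose Gauss's laws, and separate slow from fast waves by an explicit projector. By their formula, the fast part of the current $J$ is

$$(1+d^2\operatorname{curl}\operatorname{curl})^{-1}(J-\operatorname{curl}B),$$

where $d$ is a skin depth. Their uniform bounds rely on the singular operator having constant coefficients. Here it has variable coefficients, and the direct energy estimate grows at a rate of order at least $1/\varepsilon$.

We first use Gauss's laws to cancel the singular terms in the energy measured in the electron frame. One term remains. It couples the ion density perturbation to the electric field, which the energy does not control as $\kappa\to0$. The expression above, applied to the ion current alone, gives an approximate time primitive of that field and removes this term.

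We also use several established ideas:

- modulated energies for Maxwell systems, including a Poynting correction [BMP, PS, BP];
- Godunov's symmetrization of MHD [Go];
- weighted norms around accurate approximate solutions [Gu];
- preparation of data through time derivatives [Kr];
- initialization by a slow ramp [VD].

## 3. Approximate solutions

We use the following standard facts [Ka; Ma, Chapter 2]. A quasilinear symmetric hyperbolic system on $\mathbb T^3$, with smooth coefficients, sources and data, has a unique local smooth solution in both time directions. The solution continues while its $H^3$ norm stays bounded and its values stay in a compact subset of the state space. Higher norms are then bounded in terms of these bounds, the data and the sources.

For fixed positive parameters, this applies to the evolution equations in (EM).

**Lemma 4.** Let $e,b$ be $C^1$ vector fields and $U\in\mathbb R^3$. Put

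$$j=\operatorname{curl}b-\kappa\partial_te,\qquad \varsigma=\kappa\operatorname{div}e,\qquad \mathsf M=\kappa e\otimes e+b\otimes b-\tfrac12(\kappa|e|^2+|b|^2)\mathrm{Id}.$$

Then, pointwise,

$$
\begin{aligned}
&-(j-\varsigma U)\cdot(e+U\times b)+(\partial_tb+\operatorname{curl}e+U\operatorname{div}b)\cdot(b-\kappa U\times e)\\
&\qquad=\tfrac12\partial_t(\kappa|e|^2+|b|^2)+\operatorname{div}(e\times b)-U\cdot\big(\kappa\partial_t(e\times b)-\operatorname{div}\mathsf M\big).
\end{aligned}\tag{1}
$$

*Proof.* The terms without $U$ form Poynting's identity. The terms quadratic in $U$ vanish. The linear terms on the left equal

$$U\cdot\big(j\times b+\varsigma e+b\operatorname{div}b-\kappa e\times(\partial_tb+\operatorname{curl}e)\big).$$

Apply $(\operatorname{curl}a)\times a+a\operatorname{div}a=\operatorname{div}(a\otimes a-\frac12|a|^2\mathrm{Id})$ to $a=b$ and $a=e$. ∎

**Lemma 5.** Put sources $G$ and $\Gamma$ on the right of the momentum and induction equations in (M), with $\operatorname{div}\Gamma=0$. Assume that $B$ is initially divergence free. In the region $n>0$, $\kappa|u|^2<1$, the resulting system is equivalent to a symmetric hyperbolic system. Its coefficients are smooth in $(Y,\kappa,\mu)$, including at $\kappa=0$ and $\mu=0$.

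*Proof.* Add $u\operatorname{div}B$ to the left of the induction equation. Then $\operatorname{div}B$ solves a continuity equation, so it stays zero. Call the three left-hand sides $\mathcal M_1,\mathcal M_2,\mathcal M_3$.

For $y=(r,w,b)\in\mathbb R^7$, put $e=-w\times B-u\times b$ and consider

$$\frac{p'(n)}n\,r\,\mathcal M_1+w\cdot\mathcal M_2+(b-\kappa u\times e)\cdot\mathcal M_3=:\sum_{i=0}^3y\cdot S^i(Y)\partial_iY,\tag{2}$$

where $\partial_0=\partial_t$. The map $y\mapsto(p'r/n,\,w,\,b-\kappa u\times e)$ is block triangular. Its last diagonal block is $b\mapsto b+\kappa u\times(u\times b)$, with eigenvalues $1$ and $1-\kappa|u|^2$. The map is therefore invertible, and testing with all $y$ gives an equivalent system.

The fluid terms in (2) are the usual symmetrization of the Euler equations. Since $e+u\times b=-w\times B$, the electromagnetic terms equal

$$-(J-\sigma u)\cdot(e+u\times b)+(\partial_tB+\operatorname{curl}E+u\operatorname{div}B)\cdot(b-\kappa u\times e).\tag{3}$$

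The right side of (1) consists of derivatives of quadratic forms in $(e,b)$. It therefore equals $\sum_i(e,b)\cdot A^i(U)\partial_i(e,b)$ with symmetric matrices $A^i(U)$. The values and first derivatives of a field at a point are independent. Hence (1) shows that (3) equals $\sum_i(e,b)\cdot A^i(u)\partial_i(E,B)$.

Let $\Psi(Y)=(-u\times B,B)$. Then $(e,b)=\Psi'(Y)y$ and $\partial_i(E,B)=\Psi'(Y)\partial_iY$, so each $S^i$ is symmetric. Finally,

$$y\cdot S^0y=\frac{p'(n)}nr^2+(1+\mu)n|w|^2+\kappa|e|^2+|b|^2-2\kappa u\cdot(e\times b).$$

The last three terms sum to at least $(1-\sqrt\kappa|u|)|b|^2$. Thus $S^0$ is positive definite. ∎

By Lemma 5, $Y_*$ extends smoothly to $I=[-\tau,T]$ for some $\tau\in(0,1]$, still with $n_*>0$ and $\kappa_*|u_*|^2<1$. Write $f=O_\infty(a)$ if $\|f\|_{C^k(I\times\mathbb T^3)}\le C_ka$ for every $k$.

The difference of two solutions solves a linear symmetric hyperbolic system. Its Sobolev estimates and the continuation criterion give the usual stability statements:

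- If $\delta$ is small and $(G,\Gamma)=O_\infty(\varepsilon)$, the solution with parameters $(\kappa,\mu)$ and $Y(0)=Y_*(0)$ exists on $I$. It satisfies $Y-Y_*=O_\infty(\delta)$.
- Two such solutions with the same parameters differ by $O_\infty(a)$ if their sources do.

**Proposition 6.** For every $K\ge1$ and sufficiently small $\delta$, there is a smooth field $Z^K=(N_+,N_-,V_+,V_-,\bar E,\bar B)$ on $I\times\mathbb T^3$ with the following properties. It satisfies both continuity equations and all Maxwell equations in (EM) exactly. With

$$R_s:=m_s(\partial_t+V_s\cdot\nabla)V_s+\nabla h_s(N_s)-\frac{q_s}\varepsilon(\bar E+V_s\times\bar B),$$

one has

$$R_s=O_\infty(m_s\varepsilon^K),\qquad Z^K-Z_*=O_\infty(\delta),\qquad V_+-V_-=O_\infty(\varepsilon).\tag{4}$$

*Proof.* Given $Y=(n,u,B)$ and a vector field $F$, define $Z[Y,F]$ by

$$
\begin{gathered}
N_-=n,\qquad V_-=u,\qquad\bar B=B,\qquad \bar E=-u\times B-\varepsilon\nabla h_-(n)-\varepsilon\mu F,\\
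\bar\sigma=\kappa\operatorname{div}\bar E,\qquad\bar J=\operatorname{curl}B-\kappa\partial_t\bar E,\qquad
N_+=n+\varepsilon\bar\sigma,\qquad V_+=\frac{nu+\varepsilon\bar J}{N_+}.
\end{gathered}
$$

Suppose that $Y$ solves the system of Lemma 5 with $\Gamma=\varepsilon\mu\operatorname{curl}F$. Then all Maxwell equations hold. Both continuity equations hold too, since $\partial_t\bar\sigma+\operatorname{div}\bar J=0$. The residuals satisfy

$$R_-=\mu\big((\partial_t+u\cdot\nabla)u-F\big),$$

$$\sum_sN_sR_s=\sum_s\big[m_sN_s(\partial_t+V_s\cdot\nabla)V_s+\nabla p_s(N_s)\big]-\bar\sigma\bar E-\bar J\times B .$$

Where $N_\pm>0$, the last expression is a smooth function of $(\varepsilon,\kappa,\mu)$ and of the derivatives of $(Y,F)$ up to order three. At $\varepsilon=0$ it equals $\mathcal M_2(Y)$. Taylor's formula therefore gives

$$\sum_sN_sR_s=\mathcal M_2(Y)-\varepsilon\,\mathcal G(Y,F),$$

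where $\mathcal G$ is a smooth function of the same arguments.

Let $Y^0$ solve (M) without sources. Given $Y^i=(n^i,u^i,B^i)$, put $F^i=(\partial_t+u^i\cdot\nabla)u^i$, and let $Y^{i+1}$ solve (M) with

$$G=\varepsilon\mathcal G(Y^i,F^i),\qquad\Gamma=\varepsilon\mu\operatorname{curl}F^i .$$

All these solutions take the value $Y_*(0)$ at $t=0$. For small $\delta$, induction shows that $Y^0,\dots,Y^K$ exist on $I$ and satisfy

$$Y^i-Y_*=O_\infty(\delta),\qquad Y^{i+1}-Y^i=O_\infty(\varepsilon^{i+1}).$$

Set $Z^K=Z[Y^K,F^{K-1}]$. Then $R_-=\mu(F^K-F^{K-1})=O_\infty(\mu\varepsilon^K)$, and

$$\sum_sN_sR_s=\varepsilon\big(\mathcal G(Y^{K-1},F^{K-1})-\mathcal G(Y^K,F^{K-1})\big)=O_\infty(\varepsilon^{K+1}).$$

This proves the residual bounds. The other two bounds in (4) follow from the definition of $Z[Y,F]$. ∎

The equations express each time derivative of $Y^i$ at $t=0$ through spatial derivatives of $Y_*(0)$. This gives the description of $Z^K(0)$ stated in Section 2.

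## 4. The uniform energy estimate

### 4.1 The filter

Let $Q$ be the $L^2$ projection onto gradients, and let $P=1-Q$.

**Lemma 7.** For a Lipschitz vector field $X$ and $w\in H^1$,

$$\|[X\cdot\nabla,Q]w\|\le C\|\nabla X\|_\infty\|w\|,\qquad\Big|\int w\cdot(X\cdot\nabla)Qw\Big|\le C\|\nabla X\|_\infty\|w\|^2 .$$

*Proof.* The identity $(X\cdot\nabla)\nabla a=\nabla(X\cdot\nabla a)-\sum_i(\partial_ia)\nabla X_i$ shows that $P(X\cdot\nabla)Q$ has $L^2$ operator norm at most $C\|\nabla X\|_\infty$. The adjoint of $X\cdot\nabla$ is $-X\cdot\nabla-\operatorname{div}X$, so the same holds for $Q(X\cdot\nabla)P$. The commutator is the difference of these two operators. The integral equals

$$\int w\cdot P(X\cdot\nabla)Qw-\frac12\int|Qw|^2\operatorname{div}X,$$

which gives the second bound. ∎

Define

$$L=(1+\varepsilon^2\operatorname{curl}\operatorname{curl})^{-1}=Q+(1-\varepsilon^2\Delta)^{-1}P .$$

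**Lemma 8.** Suppose that $w,e,b,\theta,v$ are $C^1$, that $|v|+\varepsilon|\nabla v|\le\Lambda$, and that

$$\varepsilon(\partial_t+v\cdot\nabla)w+\varepsilon\nabla\theta=e+g,\qquad\partial_tb+\operatorname{curl}e=0 .$$

Put

$$\phi=L(\varepsilon w-\varepsilon^2\operatorname{curl}b),\qquad\psi=\phi-\varepsilon Qw .$$

Then

$$\varepsilon^{-1}\|\phi\|+\|\nabla\psi\|\le C(\|w\|+\|b\|),\tag{5}$$

and

$$(\partial_t+v\cdot\nabla)\phi=e-\varepsilon\nabla\theta+g',\qquad\|g'\|\le\|g\|+C\Lambda(\|w\|+\|b\|).\tag{6}$$

*Proof.* We have $\psi=(1-\varepsilon^2\Delta)^{-1}(\varepsilon Pw-\varepsilon^2\operatorname{curl}b)$, so Plancherel's theorem gives (5).

Since $L$ fixes gradients,

$$\partial_t\phi=L(\varepsilon\partial_tw+\varepsilon^2\operatorname{curl}\operatorname{curl}e)=e-\varepsilon\nabla\theta+Lg-\varepsilon L(v\cdot\nabla w).$$

Therefore

$$g'=Lg+\varepsilon[v\cdot\nabla,Q]w+v\cdot\nabla\psi-\varepsilon LP(v\cdot\nabla w).$$

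The first three terms are bounded using $\|L\|\le1$, Lemma 7 and (5). For the last, write $v\cdot\nabla w=\sum_i\partial_i(v_iw)-w\operatorname{div}v$ and use $\|\varepsilon LP\partial_i\|\le\frac12$. ∎

### 4.2 The estimate

Let $(n_s,v_s,B)$ and $(N_s,V_s,\bar B)$ be $C^1$ on $[t_0,t_1]\times\mathbb T^3$, where $[t_0,t_1]\subset I$. Assume that both satisfy the continuity equations and that

$$
\begin{gathered}
\Lambda^{-1}\le n_s,N_s\le\Lambda,\qquad |V_s|+|\bar B|+|\nabla_{t,x}(N_s,V_s)|\le\Lambda,\\
|V_+-V_-|\le\Lambda\varepsilon,\qquad|v_+|+\varepsilon|\nabla v_+|\le\Lambda,\qquad\kappa|V_-|^2\le1-\Lambda^{-1}.
\end{gathered}\tag{H}
$$

Let $z=(r_\pm,w_\pm,e,b)$ be a $C^1$ solution of

$$
\begin{aligned}
&\partial_tr_s+\operatorname{div}(n_sw_s+r_sV_s)=0,\\
&m_s(\partial_t+v_s\cdot\nabla)w_s+\nabla\theta_s=\frac{q_s}\varepsilon(e+V_s\times b+w_s\times B)+f_s,\\
&\partial_tb+\operatorname{curl}e=0,\qquad\operatorname{curl}b-\kappa\partial_te=\frac1\varepsilon\sum_sq_s(n_sw_s+r_sV_s),\\
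&\operatorname{div}b=0,\qquad\kappa\operatorname{div}e=\frac1\varepsilon\sum_sq_sr_s .
\end{aligned}\tag{7}
$$

We treat two cases together.

- **Difference case.** Here $(r_s,w_s,b)=(n_s-N_s,\,v_s-V_s,\,B-\bar B)$ and $\theta_s=h_s(n_s)-h_s(N_s)$. We put $\zeta_s=0$.
- **Linear case.** Here $(N_s,V_s,\bar B)=(n_s,v_s,B)$ and $\theta_s=h_s'(n_s)r_s+\zeta_s$, with given $\zeta_s\in C^1$.

In both cases,

$$n_sw_s+r_sV_s=N_sw_s+r_sv_s,\qquad V_s\times b+w_s\times B=v_s\times b+w_s\times\bar B.\tag{8}$$

**Proposition 9.** Put $S=\sum_s\big(m_s^{-1/2}\|f_s\|+\|\nabla_{t,x}\zeta_s\|\big)$. There are $\varepsilon_0,C>0$, depending only on $\Lambda$, $T$ and the pressures, such that for $\varepsilon\le\varepsilon_0$ and all $\kappa,\mu\in(0,1]$,

$$\|z(t)\|_{\mathcal E}^2\le C\Big(\|z(t_0)\|_{\mathcal E}^2+\|\zeta(t_0)\|^2+\int_{t_0}^tS^2\Big).$$

*Proof.* Write $\mathcal R$ for any quantity bounded in absolute value by $C(\|z\|_{\mathcal E}^2+S^2)$.

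**Step 1: the fluids.** Omit the index $s$. In the difference case, put

$$H=\int_N^n\big(h(y)-h(N)\big)\,dy,\qquad\Pi=\int_N^n(y-N)h'(y)\,dy .$$

Then

$$\partial_tH-\theta\partial_tr=(\theta-h'(N)r)\,\partial_tN,\qquad r\nabla\theta-\nabla\Pi=(\theta-h'(N)r)\,\nabla N .$$

In the linear case, put $\Pi=\frac12h'(n)r^2$ and $H=\Pi+r\zeta$. In both cases $|\Pi|\le Cr^2$ and

$$|\partial_tH-\theta\partial_tr|+|r\nabla\theta-\nabla\Pi|\le C\big(r^2+|r||\nabla_{t,x}\zeta|\big).$$

Integrating by parts, we obtain

$$\int rX\cdot\nabla\theta=\mathcal R\qquad\text{whenever }|X|+|\nabla X|\le C.\tag{9}$$

The first equation of (7), together with (9) for $X=V$, gives $\frac d{dt}\int H=\int nw\cdot\nabla\theta+\mathcal R$.

Multiply the second equation of (7) by $n_sw_s$ and use the continuity equation for $(n_s,v_s)$. The pressure terms cancel, and $w_s\cdot(w_s\times B)=0$. Hence

$$\frac d{dt}\int\Big(\tfrac12m_sn_s|w_s|^2+H_s\Big)=\frac{q_s}\varepsilon\int n_sw_s\cdot(e+V_s\times b)+\mathcal R.\tag{10}$$

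**Step 2: the field in the electron frame.** Put $W=(V_+-V_-)/\varepsilon$. By (H),

$$|W|+\varepsilon|\nabla_{t,x}W|\le C.\tag{11}$$

In the notation of Lemma 4, the laws of Ampère and Gauss give

$$j-\varsigma V_-=\frac1\varepsilon\sum_sq_sn_sw_s+r_+W .$$

Integrate (1) with $U=V_-(t,x)$. The terms containing derivatives of $V_-$ are bounded by $C(\kappa\|e\|^2+\|b\|^2)$. Thus

$$
\begin{aligned}
&\frac d{dt}\int\Big(\tfrac12\kappa|e|^2+\tfrac12|b|^2-\kappa V_-\cdot(e\times b)\Big)\\
&\qquad=-\int\Big(\frac1\varepsilon\sum_sq_sn_sw_s+r_+W\Big)\cdot(e+V_-\times b)+\mathcal R.
\end{aligned}\tag{12}
$$

Let $\mathcal H_0$ be the sum of the integrals differentiated in (10), for both species, and in (12). On adding these identities, the terms with a factor $1/\varepsilon$ reduce to $\int n_+w_+\cdot(W\times b)=\mathcal R$. Also $\int r_+W\cdot(V_-\times b)=\mathcal R$. Therefore

$$\frac{d\mathcal H_0}{dt}=-\int r_+W\cdot e+\mathcal R.\tag{13}$$

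**Step 3: removing the electric field.** In this step all fluid quantities belong to the ions, and we omit the index $+$. Since $m_+=1$, we have $\|w\|\le\|z\|_{\mathcal E}$.

By (8), Lemma 8 applies with $g=v\times b+w\times\bar B+\varepsilon f$. Moreover $\partial_tr+\operatorname{div}(rv+Nw)=0$. Using (6), we find

$$
\begin{aligned}
\frac d{dt}\int rW\cdot\phi={}&\int rW\cdot(e-\varepsilon\nabla\theta+g')\\
&+\int\big(r(\partial_t+v\cdot\nabla)W+N(w\cdot\nabla)W\big)\cdot\phi\\
&+\int NW\cdot(w\cdot\nabla)\psi+\varepsilon\int NW\cdot(w\cdot\nabla)Qw .
\end{aligned}
$$

The first line is $\int rW\cdot e+\mathcal R$, by (6) and by (9) with $X=\varepsilon W$. The second line and the term containing $\psi$ are $\mathcal R$, by (5) and (11).

Since $Qw$ is a gradient, its Jacobian matrix is symmetric. The last term therefore equals $\int w\cdot(X\cdot\nabla)Qw$ with $X=\varepsilon NW$. This field is uniformly Lipschitz, so the term is $\mathcal R$ by Lemma 7. We conclude that

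$$\frac d{dt}\int r_+W\cdot\phi=\int r_+W\cdot e+\mathcal R.\tag{14}$$

**Step 4: conclusion.** Put $\mathcal H=\mathcal H_0+\int r_+W\cdot\phi$. By (13) and (14), $d\mathcal H/dt=\mathcal R$.

By (5), the correction has size at most $C\varepsilon\|z\|_{\mathcal E}^2$. The density bounds and the last condition in (H) then give, for small $\varepsilon$,

$$C^{-1}\|z\|_{\mathcal E}^2-C\|\zeta\|^2\le\mathcal H\le C\|z\|_{\mathcal E}^2+C\|\zeta\|^2 .$$

Finally, $\|\zeta(t)\|\le\|\zeta(t_0)\|+\int_{t_0}^tS$. Gronwall's lemma completes the proof. ∎

### 4.3 Proof of Theorem 3

Use Proposition 6 with $K=1$, and put $z=Z-Z^1$. For small $\delta$, hypothesis (H) holds with an enlarged $\Lambda$. We are in the difference case, with

$$f_s=-m_s(w_s\cdot\nabla)V_s-R_s .$$

By (4), $S\le C(\|z\|_{\mathcal E}+\varepsilon)$, uniformly in $\mu$. Proposition 9 and Gronwall's lemma give

$$\sup_{[0,T]}\|z\|_{\mathcal E}\le C\big(\|z(0)\|_{\mathcal E}+\varepsilon\big).$$

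Since $\|Z^1-Z_*\|_{\mathcal E}\le C\delta$, the theorem follows. ∎

## 5. Existence on the whole interval

Fix $\chi\in C^\infty(I)$ with $\chi=1$ near $-\tau$ and $\chi=0$ on $[0,T]$. The *forced system* is (EM) with $\chi(t)R_s$ added to the right of the momentum equations. It still propagates Gauss's laws, and it coincides with (EM) on $[0,T]$.

**Proposition 10.** For $\nu\ge4$ and $K\ge1$ there are $\delta_0,c,C>0$ with the following property. Let $\delta\le\delta_0$, and let $Z$ be a smooth local solution of the forced system starting at $t_0\in\{-\tau,0\}$. Put $z=Z-Z^K$ and assume

$$\eta:=\|z(t_0)\|_{\mathcal E,\nu}+\varepsilon^K\le c\,\varepsilon^{5/2}\mu^3 .$$

Then $Z$ extends smoothly to $[t_0,T]$, and

$$\sup_{[t_0,T]}\|z\|_{\mathcal E,\nu}\le C\eta.\tag{15}$$

If also $\nu\ge k+3$ and $\eta\le\ell^{k+3}$, then

$$\|z\|_{C^k([t_0,T]\times\mathbb T^3)}\le C\ell^{-k-3}\eta.\tag{16}$$

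*Proof.* **Step 1: bootstrap.** Work on an interval starting at $t_0$ on which

$$\|z\|_{\mathcal E,\nu}\le\varepsilon^{5/2}\mu^3=\mu^{1/2}\ell^{5/2}.\tag{17}$$

The Sobolev inequality

$$\|a\|_\infty\le C\ell^{-3/2}\sum_{|\beta|\le2}\|(\ell\nabla)^\beta a\|\tag{18}$$

gives

$$\|D^\beta(r_\pm,w_\pm,b)\|_\infty\le C\ell\qquad(|\beta|\le\nu-2).\tag{19}$$

Thus $r_\pm,w_\pm,b$ are $O(\varepsilon)$, and their first space and time derivatives are bounded. For small $\delta$, hypothesis (H) therefore holds with a fixed $\Lambda$, both for the pair $(Z,Z^K)$ and for the pair $(Z,Z)$.

The difference case of Proposition 9 applies with $f_s=-m_s(w_s\cdot\nabla)V_s+(\chi-1)R_s$. It gives

$$\|z(t)\|_{\mathcal E}^2\le C\Big(\eta^2+\int_{t_0}^t\|z\|_{\mathcal E}^2\Big).\tag{20}$$

**Step 2: commutators.** Let $X$ be a list of components of $Z$ other than $E$. Let $\bar X$ be the corresponding components of $Z^K$, and put $\xi=X-\bar X$. For a smooth function $\Phi$ and $1\le|\alpha|\le\nu$, define

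$$\mathcal C_\alpha[\Phi]=D^\alpha\big(\Phi(X)-\Phi(\bar X)\big)-\Phi'(X)D^\alpha\xi .$$

We claim that

$$\|\mathcal C_\alpha[\Phi]\|+\ell\|\nabla_{t,x}\mathcal C_\alpha[\Phi]\|\le C\ell\sum_{|\beta|\le\nu}\|D^\beta\xi\|.\tag{21}$$

By the chain rule and Taylor's formula, $\mathcal C_\alpha[\Phi]$ is a finite sum of terms

$$a(\bar X,\xi)\prod_iD^{\gamma_i}\bar X\prod_jD^{\beta_j}\xi ,$$

where $a$ is smooth, $|\gamma_i|\ge1$, $|\beta_j|\le\nu-1$ and $\sum_j|\beta_j|\le\nu$. Each term has at least two factors besides $a$, and at least one of them is of the form $D^{\beta_j}\xi$.

One more application of $D$ gives terms of the same form, with $|\beta_j|\le\nu$ and $\sum_j|\beta_j|\le\nu+1$.

In each term, estimate a $\xi$ factor of highest order in $L^2$. Every other $\xi$ factor has order at most $\lfloor(\nu+1)/2\rfloor\le\nu-2$, so it is $O(\ell)$ by (19). Every factor $D^{\gamma_i}\bar X$ is also $O(\ell)$. This proves (21).

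Next put

$$\mathcal T_s=[D^\alpha,v_s\cdot\nabla]w_s+D^\alpha\big((w_s\cdot\nabla)V_s\big).$$

The commutator is a sum of products $\ell^{-1}D^\beta v_s\,D^\gamma w_s$ with $|\beta|,|\gamma|\ge1$ and $|\beta|+|\gamma|\le\nu+1$. Writing $v_s=V_s+w_s$ and arguing as above, we get

$$\|\mathcal T_s\|\le C\sum_{|\beta|\le\nu}\|D^\beta w_s\|\le Cm_s^{-1/2}\|z\|_{\mathcal E,\nu}.\tag{22}$$

**Step 3: corrected derivatives.** A commutator left in Ampère's law would be paired with the electric field and would cost a factor $\kappa^{-1/2}$. We avoid this by absorbing it into the velocity. Define

$$c_s=\frac{\mathcal C_\alpha[n_sv_s]}{n_s},\qquad\zeta_s=\mathcal C_\alpha[h_s(n_s)],\qquad\tilde w_s=D^\alpha w_s+c_s .$$

Then, exactly,

$$D^\alpha(n_sv_s-N_sV_s)=n_s\tilde w_s+(D^\alpha r_s)v_s,$$

$$D^\alpha\big(h_s(n_s)-h_s(N_s)\big)=h_s'(n_s)D^\alpha r_s+\zeta_s .$$

Apply $D^\alpha$ to the difference of the equations for $Z$ and $Z^K$. The field

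$$\tilde z_\alpha=(D^\alpha r_\pm,\tilde w_\pm,D^\alpha e,D^\alpha b)$$

then solves (7) in the linear case, with

$$f_s=D^\alpha\big((\chi-1)R_s\big)-m_s\mathcal T_s+m_s(\partial_t+v_s\cdot\nabla)c_s+\frac{q_s}\varepsilon\big(\mathcal C_\alpha[v_s\times B]-c_s\times B\big).$$

By (21),

$$\|c_s\|+\ell\|\nabla_{t,x}c_s\|+\|\mathcal C_\alpha[v_s\times B]\|\le C\ell\,m_s^{-1/2}\|z\|_{\mathcal E,\nu},$$

$$\|\zeta_s\|+\ell\|\nabla_{t,x}\zeta_s\|\le C\ell\|z\|_{\mathcal E,\nu}.$$

Together with (4) and (22), these bounds give

$$S\le C\varepsilon^K+C\Big(1+\frac\ell{\varepsilon\mu}\Big)\|z\|_{\mathcal E,\nu},\qquad\|\tilde z_\alpha-D^\alpha z\|_{\mathcal E}\le C\ell\|z\|_{\mathcal E,\nu}.$$

Recall that $\ell=\varepsilon\mu$. Apply Proposition 9 to each $\tilde z_\alpha$, sum over $\alpha$, and add (20). For small $\varepsilon$, the error $C\ell^2\|z(t)\|_{\mathcal E,\nu}^2$ is absorbed on the left. We obtain

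$$\|z(t)\|_{\mathcal E,\nu}^2\le C\Big(\eta^2+\int_{t_0}^t\|z\|_{\mathcal E,\nu}^2\Big).$$

Gronwall's lemma gives $\|z(t)\|_{\mathcal E,\nu}\le C\eta$. For small $c$, this strictly improves (17).

At fixed positive parameters, (17) bounds the $H^\nu$ norm of $Z$, and (19) keeps the densities away from zero. The continuation criterion gives existence up to $T$, and (15) follows.

**Step 4: pointwise bounds.** If $\nu\ge k+3$, then (15) and (18) give

$$\|(r_\pm,w_\pm,b)\|_{C^{k+1}_{t,x}}\le C\mu^{-1/2}\ell^{-k-5/2}\eta\le C\ell^{-k-3}\eta .$$

The ion equation expresses the electric field as

$$e=\varepsilon\Big((\partial_t+v_+\cdot\nabla)w_++(w_+\cdot\nabla)V_++\nabla\big(h_+(n_+)-h_+(N_+)\big)+(1-\chi)R_+\Big)-V_+\times b-w_+\times B .$$

When $\eta\le\ell^{k+3}$, this gives $\|e\|_{C^k_{t,x}}\le C\ell^{-k-3}\eta$, with no dependence on $\kappa$. This proves (16). ∎

### Proof of Theorem 1

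Take $\nu=k+4$ and an integer $K\ge(1+A)(k+3)+1$. Since $\ell\ge\varepsilon^{1+A}$,

$$\varepsilon^K\le\varepsilon\,\ell^{k+3}\le\varepsilon\cdot\varepsilon^{5/2}\mu^3 .$$

Solve the forced system with $Z(-\tau)=Z^K(-\tau)$. Near $-\tau$ we have $\chi=1$, so $Z^K$ solves the same problem there. By uniqueness, $Z=Z^K$ near $-\tau$. Hence $\|z(-\tau)\|_{\mathcal E,\nu}=0$, however small $\kappa$ is.

For small $\delta$, Proposition 10 applies with $\eta=\varepsilon^K$. The solution exists on $[-\tau,T]$ and satisfies $\|Z-Z^K\|_{C^k}\le C\varepsilon$. On $[0,T]$ the forcing vanishes, so $Z$ solves (EM) exactly. Finally, (4) gives $\|Z-Z_*\|_{C^k}\le C\delta$. ∎

### Proof of Theorem 2

Part (a) is Proposition 10 with $t_0=0$.

For (b), put $\nu=k+4$ and $\lambda=\varepsilon\kappa\mu$, so that $\ell\ge\lambda\ge\varepsilon^{1+2A}$. The evolution equations in (EM) can be written as

$$\lambda\partial_tZ=\mathcal N(Z,\nabla Z),$$

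where $\mathcal N$ is smooth in its arguments and in $(\varepsilon,\kappa,\mu)\in[0,1]^3$. The field $Z^K$ satisfies the same equation up to $O_\infty(\varepsilon^K)$.

By induction, $(\lambda\partial_t)^iZ$ is a smooth function of the parameters and of the spatial derivatives of $Z$ up to order $i$. The same formula holds for $Z^K$, up to $O_\infty(\varepsilon^K)$. The assumption on the data therefore implies

$$\eta=\|(Z-Z^K)(0)\|_{\mathcal E,\nu}+\varepsilon^K\le C\lambda^{-\nu}\varepsilon^K .$$

Choose $K\ge(1+2A)(2k+7)+k+1$. Then $\eta\le C\varepsilon^{k+1}\ell^{k+3}$. For small $\delta$, Proposition 10 applies, and (16) gives

$$\|Z-Z^K\|_{C^k([0,T]\times\mathbb T^3)}\le C\varepsilon^{k+1}\le\varepsilon^k .\qquad∎$$
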